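# Classification of horospherical measures and horosphere closures in invariant subvarieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the ergodic horospherical Radon measures on every orbit closure of translation surfaces, with no assumption on saddle connections. They are all finite and affine, and taking supports is a bijection from the normalized measures to the closures of horospheres. This settles two questions of Smillie, Smillie, Weiss and Ygouf.

## 1. Introduction

Let $\mathcal M$ be a $GL_2^+(\mathbb R)$-orbit closure in a stratum of translation surfaces $q=(X,\Sigma,\omega)$, and let $\mathcal M^1$ be its area-one locus. By [EM, EMM], the periods $[\omega]=x+iy$ identify $\mathcal M$ locally with $V\oplus iV$. Here $V\subset H^1(X,\Sigma;\mathbb R)$ carries a monodromy-invariant Lebesgue measure $dx$.

The *horosphere* $W(q)\subset\mathcal M^1$ is the leaf through $q$ of the foliation $y=\text{const}$. A Radon measure on $\mathcal M^1$, possibly infinite, is *horospherical* if its conditional measures on horospheres are the natural affine volumes. It is *ergodic* if every Borel union of horospheres is null or conull. The basic example is the flat $SL_2(\mathbb R)$-invariant probability measure $m_{\mathcal M}$.

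**Previous results.** Lindenstrauss–Mirzakhani [LM] and Hamenstädt [H] solved the analogous classification problem for measured laminations, which corresponds to the principal stratum of quadratic differentials. For general $\mathcal M$, the best results I know are those of Smillie–Smillie–Weiss–Ygouf [SSWY], numbered here as in the arXiv version:

- A horospherical measure for which almost every surface has no horizontal saddle connection is a multiple of $m_{\mathcal M}$ (Theorem 1.2).
- If $q$ has no horizontal cylinder, then $W(q)$ is dense (Theorem 1.3). A description of the other closures is sketched in Remark 7.3.
- The ergodic measures are classified for the eigenform loci in $\mathcal H(1,1)$ (Theorem 5.4).

They leave open whether "saddle connection" can be replaced by "cylinder" in the first result, and whether all ergodic horospherical measures are finite. They also note that no classification is known for $\mathcal H(2)$.

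**The new result.** Orient horizontal saddle connections to the right. Call one of them, $\sigma$, *free* if some $w\in V$ is positive on $\sigma$, nonnegative on all horizontal saddle connections, and zero on the core curves of all horizontal cylinders. Otherwise call $\sigma$ *tied*. Saddle connections on the boundary of a horizontal cylinder are always tied.

**Theorem.** To each $q\in\mathcal M^1$ one can associate an ergodic horospherical probability measure $\nu_q$ so that the following hold.

**(a)** The measure $\nu_q$ is induced on area one by Lebesgue measure on a connected immersed affine suborbifold $\Omega_q\ni q$ of $\mathcal M$. Locally, $\Omega_q$ is defined by requiring that the tied saddle connections of $q$ stay horizontal and that the horizontal cylinders of $q$ keep their heights.

**(b)** Every ergodic horospherical measure is a multiple of some $\nu_q$. In particular, it is finite.

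**(c)** For every $q$, we have $\overline{W(q)}=\operatorname{supp}\nu_q$. Distinct ergodic horospherical probability measures have distinct supports.

**(d)** A horospherical measure, ergodic or not, for which almost every surface has no horizontal cylinder is a multiple of $m_{\mathcal M}$.

The space $\Omega_q$ is defined precisely in §3 and §7. In §8 we list the measures for $\mathcal H(2)$.

**Method.** We move along a leaf so as to collapse all horizontal saddle connections. This identifies transversals to the foliation with transversals in a finite cover of a boundary component of $\mathcal M$, where the saddle connections have disappeared. There a mixing argument in the style of Margulis applies, as in [LM, SSWY]. An exact volume formula then shows which of the resulting measures are locally finite, and that those are finite. The idea of passing to a subsurface and then testing local finiteness comes from [LM]. The first step of Proposition 3.1 adapts an argument of Apisa and Wright [SSWY, Appendix A].

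## 2. Conventions and quoted results

We regard $\mathcal M$ as a connected orbifold properly immersed in the stratum, so a self-crossing point is counted once per branch. The crossing locus is null in each leaf, so this does not affect the classification. For the same reason the results below apply to each branch, after a small move along the leaf.

Write $g_t=\operatorname{diag}(e^t,e^{-t})$, and let $u_s$ be the horocycle flow $x\mapsto x+sy$. Write $q+\zeta$ for the endpoint of the straight path from $q$ that changes the periods by $\zeta$. Let $\operatorname{sys}$ denote the length of the shortest saddle connection.

It is convenient to allow all areas. A *leaf* is a leaf of $y=\text{const}$ in $\mathcal M$. A measure is *invariant* if it is locally of the form $dx\,d\lambda(y)$. Horizontal scaling gives $\mathcal M\cong\mathbb R_+\times\mathcal M^1$, and
$$\nu\longmapsto s^{\dim V-1}ds\,d\nu$$
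is a bijection from horospherical measures to invariant Radon measures. Invariant measures are $u_s$-invariant, since $u_s$ acts on leaves by translations. We use the same terms on other spaces with period coordinates.

We use five known facts.

**(F1) Nondivergence** [MinW]. Fix $\delta,\eta>0$ and a compact interval of positive areas. Consider surfaces with area in this interval and no horizontal saddle connection shorter than $\eta$. There is a compact set $C$ in which the horocycle orbit of every such surface spends a lower asymptotic proportion at least $1-\delta$ of its time. By Fatou's lemma, a $u_s$-invariant measure carried by such surfaces gives $C$ at least $1-\delta$ times its total mass, even if that mass is infinite.

**(F2) Cylinders** [SW, W]. Every horocycle orbit closure contains a horizontally periodic surface. Cylinders are called $\mathcal M$-parallel if they remain parallel on nearby surfaces of $\mathcal M$. For a full $\mathcal M$-parallel class with heights $t_j$ and core curves $\delta_j$, we have $\sum t_j\delta_j^*\in V$, where $\delta_j^*$ denotes intersection with $\delta_j$.

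**(F3) The boundary** [MirW], [CW, Theorem 1.2]. Let $b=(Y,\Sigma_Y,\omega_Y)$ be a possibly disconnected translation surface, and let $q_n\in\mathcal M$. Suppose there are embeddings $f_n:Y\setminus U_n\to X_n$, with $U_n$ shrinking to $\Sigma_Y$, such that $f_n^*\omega_n\to\omega_Y$ and the injectivity radius tends uniformly to zero off the image. Then $H^1(Y,\Sigma_Y)$ is naturally a subspace of $H^1(X_n,\Sigma_n)$.

For large $n$, the subspaces $V_{\mathbb C}\cap H^1(Y,\Sigma_Y;\mathbb C)$ take finitely many values. Each is the tangent space at $b$ to a branch of an invariant subvariety, meaning an irreducible algebraic variety locally defined by real linear equations in periods. In particular, each contains $[\omega_Y]$.

**(F4) Products** [CW, Corollaries 7.4 and 7.10], [AW, §3.2]. An invariant subvariety of a product of strata is a product of *prime* ones. In a prime one, the ratios of the areas of the components are constant. The tangent space of any invariant subvariety has symplectic image under the projection $p$ to absolute cohomology.

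**(F5) Contraction and the Hopf argument.** The norm $\|\zeta\|_b=\sup_\sigma|\zeta(\sigma)|/|\sigma|$, taken over saddle connections, defines a proper Finsler metric on each stratum. For real $v$, the function $\|e^{-t}v\|_{g_tb}$ is nonincreasing. It tends to zero if $\int x\wedge v=0$ and $g_tb$ returns to a compact set at arbitrarily large times [AG, Proposition 4.3]. The symmetric statement holds for negative times.

For a flow preserving a finite Borel measure on a metric space, and $f\in L^2$, every weak accumulation point of $f\circ g_t$ as $t\to\infty$ is constant on stable sets and on unstable sets, outside a null set [C].

## 3. Chambers

A *pair* $(q,\Xi)$ consists of $q\in\mathcal M$ and a set $\Xi$ of its horizontal saddle connections. It is *exact* if $\Xi$ contains all of them.

Let $K\subset X$ be the union of $\Sigma$, of $\Xi$, and of the horizontal cylinders whose boundaries lie in $\Xi$. By Gauss–Bonnet, these cylinders are the annular components of $X\setminus(\Sigma\cup\Xi)$. Denote their heights by $h_i$ and their core curves by $\gamma_i$. Put $h=\min h_i$, with $h=1$ if there are none. Let $\ell\in\mathbb R^\Xi$ be the vector of lengths of $\Xi$, and let $a$ be the area of $X\setminus K$. Then
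$$\operatorname{area}(q)=a+\sum_i h_i\,\ell(\gamma_i).$$
Set
$$E=V\cap H^1(X,K;\mathbb R),\qquad Q=V/E\subset H^1(K,\Sigma;\mathbb R).$$

For small $u\in V$ and $v\in E$, the set $K$ persists on $q+u+iv$ with the same heights. These charts make the set $\mathcal Z$ of pairs a disjoint union of affine orbifolds, with an immersion $\pi:\mathcal Z\to\mathcal M$. Only countably many components have a given list of heights, since there are countably many isotopy classes of arcs.

Nearby surfaces in a leaf are related by piecewise affine homeomorphisms preserving $dy$. Hence $\pi$ maps leaves onto leaves, and exactness is constant on leaves.

Let $\Lambda$ be the image of $V$ in $\mathbb R^\Xi$, and let $T=\ker(Q\to\Lambda)$. The space $T$ lies in the Euclidean space of twists of the cylinders. A superscript $+$ on $V$, $Q$ or $\Lambda$ means "positive on every element of $\Xi$". Normalize Lebesgue measure $dv$ on $E$ so that $dx$ is the product of $dv$ and the Euclidean measures on $T$ and $\Lambda$. This normalization is canonical, so
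$$m=dx\,dv$$
is a well-defined invariant measure on each component of $\mathcal Z$.

A pair is *$\eta$-thick* if every saddle connection outside $\Xi$ has length at least $\eta$. It is *collapsible* if, for some $\eta>0$, its leaf contains a sequence of $\eta$-thick pairs with bounded area and $\ell\to0$. We show in §4 that the collapsible pairs form an open set. Its connected components are the **chambers**.

A chamber is **tied** if no nonzero $\ell\in\Lambda$ satisfies $\ell\ge0$ and $\ell(\gamma_i)=0$ for all $i$.

There are two extreme cases.

- If $\Xi=\emptyset$, then $\mathcal M$ itself is a tied chamber and $m$ is the flat measure.
- If $K=X$, then $E=0$ and the component is a single leaf of horizontally periodic surfaces. It is a tied chamber, as one sees by scaling $x$. Its horosphere is closed and has finite volume [SSWY, Proposition 5.3].

Until §7 we assume $K\ne X$.

**Proposition 3.1.** Every exact pair is collapsible.

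*Proof.* Let $(q,\Xi)$ be exact. The horizontal flow is minimal on each component of $X\setminus K$.

*Step 1: a collapsing path.* By (F2), choose $q_n=u_{s_n}q$ converging to a horizontally periodic surface. For large $n$, the horizontal cylinders of the limit persist on $q_n$ with disjoint interiors. They are nearly horizontal, have heights bounded below, and fill all but $o(1)$ of the area.

Each $\mathcal M$-parallel class of these cylinders is either horizontal on $q_n$, and then lies in $K$, or is not horizontal. Let $D_1,\dots,D_k$ be the non-horizontal cylinders. The length of a horizontal crossing of $D_j$ tends to infinity with $n$, whereas the horizontal leaves in $K$ have bounded length. So for large $n$ the interiors of the $D_j$ miss $K$. The areas of the components of $X\setminus K$ do not depend on $n$, so each component contains some $D_j$.

Replace $q$ by such a $q_n$. By (F2), there is $v=\sum t_j\delta_j^*\in V$ with all $t_j>0$, where the core $\delta_j$ of $D_j$ is oriented so that $\delta_j^*=1$ on a rightward crossing. Represent $v$ by the closed form $\alpha$ that is constant on each $D_j$ and zero elsewhere.

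Since $\alpha(\partial_x)\ge0$, the form $\alpha+\epsilon\,dx+i\,dy$ defines a translation surface $q_\epsilon$ for every $\epsilon>0$. It is obtained by widening the $D_j$ and scaling horizontally, so it lies in the leaf of $q$. As $\epsilon\to0$, its area is bounded and $\ell\to0$.

*Step 2: thickness.* On each incoming or outgoing horizontal separatrix of $q$ that is not in $\Xi$, choose an initial segment that crosses some $D_j$. Let $\Gamma$ be the union of these segments and $\Xi$. Put $t=\min t_j$. Choose $\eta<t/2$ so that $\eta\|\alpha\|_\infty<t/2$ and no upward vertical segment of length in $(0,\eta]$ starting on $\Gamma$ ends in $\Sigma$.

Consider an upper half-plane sector at $z\in\Sigma$. Follow its base along $\Gamma$ in both directions, always leaving angle $\pi$ above. Either the path closes up along the bottom of a cylinder, or it ends on both sides with a chosen segment. In both cases the strip of height $\eta$ above it contains no point of $\Sigma$.

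In the second case, the real coordinate of $q_\epsilon$, centered at $z$, is at least $t/2$ on the right side of the strip and at most $-t/2$ on its left side. So in either case no saddle connection of $q_\epsilon$ shorter than $\eta$ starts into this sector. Every saddle connection outside $\Xi$ is non-horizontal, so it starts into such a sector at one end. Hence $q_\epsilon$ is $\eta$-thick. ∎

## 4. Limits and rays

Fix a component $\mathcal N$ of $\mathcal Z$. Replace it by a finite manifold cover whose monodromy fixes each element of $\Xi$, fixes each end of $X\setminus K$, and is trivial on $H^1(X,K;\mathbb Z/3)$. The conclusions about chambers in §§4–6 (openness, finiteness, density and uniqueness) descend from such a cover. Constants may depend on $\mathcal N$.

Let $q_n\in\mathcal N$ with $\ell(q_n)\to0$. Write $q_n\to b=(Y,\Sigma_Y,\omega_Y)$ if there are unions $U_n$ of discs shrinking to $\Sigma_Y$ and embeddings $f_n:Y\setminus U_n\to X_n\setminus K_n$ such that:

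- $\sup|f_n^*\omega_n-\omega_Y|\to0$;
- the rest of $X_n\setminus K_n$ consists of annular neighborhoods of its ends, lying within $o(1)$ of $K_n$.

This is a convergence as in (F3), and it identifies $H^1(Y,\Sigma_Y)$ with $H^1(X_n,K_n)$.

We let $b$ carry the labels of the ends and the mod 3 structure, and require $f_n$ to respect them. Then $b$ lies in a manifold $\mathcal H'$ that finitely covers a finite union of products of strata.

*The limit is unique, and so is the identification of cohomology for large $n$.* Indeed, given two systems of embeddings, the maps $(f_n')^{-1}f_n$ subconverge to a translation equivalence respecting the labels and the mod 3 structure, and an automorphism of this kind is trivial.

Consider a triangulation by saddle connections that contains $\Xi$. A triangle is *thin* if it has a side in $\Xi$, and *big* otherwise. The triangulation is *$c$-good* if big triangles have area at least $c$ and sides at most $1/c$, and thin triangles have vertical height at least $c$.

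**Lemma 4.1.** Let $q_n\in\mathcal N$ have bounded area and $\ell(q_n)\to0$.

1. If the $q_n$ have $c$-good triangulations, a subsequence converges to a surface glued from the limits of the big triangles.
2. If $q_n\to b$, then $q_n$ is eventually $\eta$-thick, with $\eta=\min(\operatorname{sys}(b)/8,\,h/2)$.
3. If the $q_n$ are $\eta$-thick, they eventually have $c$-good triangulations, where $c$ depends only on $\eta$ and the area bound.

*Proof.* (1) Pass to a subsequence with constant combinatorics and convergent big triangles. Each thin triangle has exactly two non-horizontal sides, and along these the thin triangles form chains. The closed chains are the cylinders of $K$. Every other chain is a trapezoid of width $o(1)$ and height at least $c$, lying between two sides of big triangles.

Glue each such pair of sides in the limit to obtain $Y$. Then $X_n\setminus K_n$ is obtained from $Y\setminus\Sigma_Y$ by changing the triangles by $o(1)$ and inserting strips of width $o(1)$ along some non-horizontal edges. This gives the maps $f_n$, provided $U_n$ shrinks slowly enough.

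(2) Remove from $Y$ the discs of radius $\operatorname{sys}(b)/4$ about $\Sigma_Y$. For large $n$, a saddle connection shorter than $\eta$ misses the image of what remains. It also misses the middle circles of the cylinders of $K_n$. So it lies in a regular neighborhood of the graph $\Sigma\cup\Xi$, and is homotopic rel endpoints to a reduced edge path in this graph. That path is a flat geodesic, since distinct horizontal prongs make angles at least $\pi$. Geodesics are unique in their homotopy classes, so the saddle connection belongs to $\Xi$.

(3) Use a Delaunay triangulation [MS]. For large $n$, the developed disc with diameter $\sigma\in\Xi$ meets no further singular point. Otherwise there would be a non-horizontal saddle connection no longer than $\sigma$. So $\sigma$ is a Delaunay edge.

A point at distance $R\ge2\sqrt{\operatorname{area}}$ from $\Sigma$ lies in a cylinder of height at least $R$, because the disc of radius $R/2$ about it cannot embed. The circumference is at most $\operatorname{area}/R$. If this is less than $\eta$, the cylinder belongs to $K$, and $R\le\max h_i$. Hence all circumradii are bounded by some $R_0$.

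A triangle with two sides of length at least $\eta$ and circumradius at most $R_0$ has height at least $\eta^2/(2R_0)$ over its third side. This gives the bounds for both kinds of triangle. ∎

A **ray** is a path $r=(r_\epsilon)_{0<\epsilon\le\epsilon_0}$ in $\mathcal N$ with periods
$$v+\epsilon w+iy,\qquad v\in E,\quad w\in V^+,$$
along which one fixed triangulation is $c$-good for some $c>0$. A ray lies in a single leaf.

By the proof of Lemma 4.1(1), a ray converges as $\epsilon\to0$ to a surface $\beta(r)\in\mathcal H'$. Its periods are $v+i(y-y_K)$, where $y_K=\sum h_i\gamma_i^*$ is the contribution of the cylinders to $y$. The collapse map $X\setminus K\to Y\setminus\Sigma_Y$ is piecewise affine, preserves $dy$, and matches horizontal leaves bijectively. Therefore
$$r\text{ is exact}\iff\beta(r)\text{ has no horizontal saddle connection.}\tag{1}$$

**Lemma 4.2.** Suppose $q_n\to b$, where $q_n$ has periods $x_n+iy_n$. Put $v=\operatorname{Re}[\omega_Y]$. For large $n$, the path
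$$s\mapsto v+s(x_n-v)+iy_n,\qquad 0<s\le1,$$
is a ray $r^n$ with $r^n_1=q_n$. Its constant $c$ is uniform for $b$ in a compact set. Moreover $\beta(r^n)\to b$, and $r^n_{s_n}\to b$ for every choice of $s_n\in(0,1]$.

*Proof.* By (F3), $v\in E$ at $q_n$ for large $n$. Lemma 4.1(2) and (3) give $c$-good triangulations of $q_n$. Along subsequences, their big triangles converge to a triangulation of $b$, by Lemma 4.1(1) and uniqueness of limits. So $x_n-v\to0$ on the sides of big triangles.

Along the stated path, the big triangles therefore change by $o(1)$. The thin ones keep their heights and have their bases multiplied by $s$. So the triangulation stays $c/2$-good. The convergence statements follow from Lemma 4.1(1). ∎

Thus a pair is collapsible if and only if its leaf contains a ray. Using its triangulation, a ray $r$ can be deformed in two ways, after decreasing $\epsilon_0$.

- **(R1)** We may replace $w$ by any $w'\in V^+$. This changes neither the leaf nor $\beta(r)$.
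- **(R2)** For small $\zeta\in E_{\mathbb C}$, the path $r+\zeta$ is a ray, and $\beta(r+\zeta)=\beta(r)+\zeta$.

For (R2), note that a thin triangle outside $K$ has the same height as a side of a big triangle. The permitted size of $\zeta$ is uniform for $\beta(r)$ in a compact set, because Lemma 4.2, applied to points of $r$, supplies a triangulation of $r$ with uniform $c$.

By (R2), the collapsible set is open. Also, **$m$-almost every point of a chamber is exact**. Indeed, (F3) gives $[\omega_Y]\in E_{\mathbb C}$. So each saddle connection of a surface $\beta(r)+\zeta$ is a nonzero functional on $E$, and is horizontal only for a null set of $\operatorname{Im}\zeta$. Now apply (1).

## 5. The boundary of a chamber and its volume

Fix a chamber $\Omega\subset\mathcal N$ and put $e=\dim E$. By (F3), $y-y_K\in E$ on a ray. Since $y_K$ is parallel, this holds on all of $\mathcal N$. We may therefore scale $X\setminus K$ vertically without changing $K$. In particular,
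$$\phi_t(x,y)=\bigl(e^{-t}x,\ y_K+e^t(y-y_K)\bigr)$$
is a flow on $\Omega$. It acts on $X\setminus K$ by $g_{-t}$, preserves $a$, and permutes leaves.

The monodromy of $\mathcal N$ acts on $Q$ through a group $\Delta$ of multitwists
$$w\mapsto w+\sum n_i\,w(\gamma_i)\,\gamma_i^*,\qquad n_i\in\mathbb Z.$$
This action is free and properly discontinuous on $Q^+$. The class of $x$ in $Q^+/\Delta$ is the *shape* of a pair.

Let $\Omega_\kappa$ be the set of points of $\Omega$ with shape $\kappa$. It is locally modeled on $E\oplus iE$, so it has a volume $\operatorname{vol}=dv\,dv$. The measure $m$ is the integral of these volumes over $Q^+/\Delta$. Put
$$\rho(\kappa)=\operatorname{vol}(\Omega_\kappa\cap\{a<1\}).$$
The flow $\phi_t$ and vertical scaling give
$$\rho(\epsilon\kappa)=\rho(\kappa),\qquad \operatorname{vol}(\Omega_\kappa\cap\{a<s\})=s^e\rho(\kappa).\tag{2}$$

Let $\mathcal B_\kappa$ be the set of germs at $\epsilon=0$ of rays in $\Omega$ for which $w$ has class $\kappa$, modulo replacing $w$ by $w+u$ with $u\in E$.

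Let $D\subset\mathcal H'$ be a small convex period chart. By the uniformity in (R2), every $r$ with $\beta(r)\in D$ lies in a *sheet*
$$\{r+\zeta:\ \zeta\in E_{\mathbb C},\ \beta(r)+\zeta\in D\}.$$
The map $\beta$ sends this sheet bijectively onto $D\cap E_{\mathbb C}$, and two sheets over $D$ that meet coincide. So $\mathcal B_\kappa$ is a Hausdorff complex manifold, immersed in $\mathcal H'$ by $\beta$, with volume $dv\,dv$. Write $a$ also for the area of $\beta(r)$. The flow $\phi_t$ induces on $\mathcal B_\kappa$ the lift of $g_{-t}$.

Choose representatives $\bar w,\bar w'\in Q^+$ of two shapes $\kappa,\kappa'$. Along a ray of shape $\kappa$, exactly one parallel identification of $V/E$ with $Q$ sends $w$ to $\bar w$. Using (R1), replace $w$ by a lift of $\bar w'$. This is a volume-preserving bijection $\mathcal B_\kappa\to\mathcal B_{\kappa'}$ commuting with $\beta$. Hence
$$\rho_0=\operatorname{vol}(\mathcal B_\kappa\cap\{a<1\})>0$$
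does not depend on $\kappa$. We will prove that $\rho(\kappa)=\rho_0<\infty$.

**Lemma 5.1.** $\rho_0\le\rho(\kappa)$ for every $\kappa$.

*Proof.* Take finitely many disjoint compact sets $A_i\subset\mathcal B_\kappa\cap\{a<1\}$, each inside a sheet $\{r^i+\zeta\}$. For small $\epsilon$, the maps $r^i+\zeta\mapsto r^i_\epsilon+\zeta$ take values in $\Omega_{\epsilon\kappa}\cap\{a<1\}$ and locally preserve volume. By (2), it suffices to show that together they are injective on $\bigcup A_i$ for small $\epsilon$.

Suppose not. Then for some $\epsilon_n\to0$ there are two distinct points with the same image $q_n$. Pass to a subsequence along which these points converge to $r$ and $r'$, each represented by a ray of the form $r^i+\zeta$.

The sequence $q_n$ converges to both $\beta(r)$ and $\beta(r')$. So these are the same point $b$, with the same identification of $H^1(X,K)$. Hence $r$ and $r'$ have the same $v$ and the same $y-y_K$, and
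$$r'_{\epsilon_n}=r_{\epsilon_n}+\xi_n,\qquad \xi_n\in E,\quad \xi_n\to0.$$
A ray is determined by $v$ and its value at one parameter. Thus $r'_\epsilon=r_\epsilon+(\epsilon/\epsilon_n)\xi_n$, and $r=r'$ in $\mathcal B_\kappa$. Since the $A_i$ are disjoint, $r$ and $r'$ are the same ray, and so $\xi_n\ne0$.

The segment from $r_{\epsilon_n}$ with displacement $\xi_n$ is therefore a closed loop with trivial monodromy on $E$. So $r_{\epsilon_n}=r_{\epsilon_n}+k\xi_n$ for every integer $k$ with $k\xi_n$ small. Along a subsequence, choose $k_n$ so that $k_n\xi_n$ tends to a small $\xi\ne0$. Then $b=b+\xi$, a contradiction. ∎

**Lemma 5.2.** For compact $A\subset\Lambda^+$, we have $m(\Omega\cap\{\ell\in A,\ 1<a<2\})<\infty$. Consequently $\rho_0<\infty$.

*Proof.* In a small chart of $\mathcal M$, only finitely many isotopy classes of arcs occur as saddle connections of bounded length. Each choice of $\Xi$, with its heights, contributes a subset of one affine subspace, and determines the normalization of $dv$. So the image in $\mathcal M$ of the restriction of $m$ to this set is locally finite.

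This image is $u_s$-invariant. Almost every pair is exact, so its horizontal saddle connections have lengths bounded below. By (F1) the total mass is finite.

By (2), $\rho(\kappa)$ is then finite for almost every $\kappa$. Apply Lemma 5.1. ∎

By scaling, every subset of $\mathcal B_\kappa$ on which $a$ is bounded has finite volume.

**Lemma 5.3.** The map $\beta:\mathcal B_\kappa\to\mathcal H'$ is proper. Each component of $\mathcal B_\kappa$ finitely covers the normalization of an invariant subvariety.

*Proof.* By (F3), the image of a sheet is a branch of an invariant subvariety. So $p(E)\subset H^1(Y)$ is symplectic, by (F4).

Combine the symplectic volume on $p(E)$ with the Euclidean volume on $E\cap\ker p$, viewing $\ker p$ as a quotient of $\mathbb R^{\Sigma_Y}$. The resulting measure on $E$ depends only on the subspace $E$ and the topology of $X\setminus K$. It is thus parallel over $\mathcal N$, and equals a constant multiple of $dv$. Hence the volume of a sheet depends only on its image.

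Suppose $\beta(r^n)\to b$. Choose points on $r^n$ so close to their limits that they converge to $b$. By (F3), along a subsequence the sheets through the $r^n$ over a fixed chart about $b$ all have the same image. They therefore have the same positive volume, so there are only finitely many of them. A further subsequence lies in one sheet and converges. This proves properness.

By analytic continuation, each component of $\mathcal B_\kappa$ maps to the normalization of a single invariant subvariety. This map is a proper local isomorphism, hence a finite covering. ∎

**Lemma 5.4.** $\rho(\kappa)\le\rho_0$ for every $\kappa$.

*Proof.* Fix a compact set $A\subset\Omega_\kappa\cap\{a<1\}$ and $\delta>0$.

*Step 1: there is $\eta>0$ such that, for all $t\ge0$, all but volume $\delta$ of $\phi_tA$ is $\eta$-thick.*

By compactness it suffices to treat a small neighborhood $\{q+\zeta:\zeta\in E_{\mathbb C}\}$ of a point $q\in A$. Join $q$ within its leaf to a ray $r$, and cover the joining path by finitely many triangulation charts. Composing the piecewise affine maps between these surfaces with the collapse map gives a map from the part $X\setminus K$ of $q+\zeta$ to $\beta(r+\zeta)$. It preserves $dy$, sends ends to marked points, and has derivative bounded uniformly in $\zeta$.

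This derivative is upper triangular. So after applying $g_{-t}$ to source and target, it is bounded by a constant $M$ independent of $t\ge0$.

Suppose $q+\zeta$ is exact, and consider a saddle connection outside $\Xi$ on $\phi_t(q+\zeta)$. It is non-horizontal. Either it starts by crossing a cylinder of $K$, or its initial segment in $X\setminus K$ maps to a path between marked points with nonzero holonomy. Its length is therefore at least
$$\min\bigl(h,\ \operatorname{sys}(g_{-t}\beta(r+\zeta))/M\bigr).$$
On the space of rays, $g_{-t}$ preserves area and volume, and sets of bounded area have finite volume. So the volume of the set of $\zeta$ where this minimum is less than $\eta$ tends to zero with $\eta$, uniformly in $t$.

*Step 2: the thick part is covered by charts coming from rays.*

By Lemma 4.1, limits of $\eta$-thick sequences with $a<1$ and $\ell\to0$ lie in a compact set $C\subset\mathcal H'$ of surfaces of area at most one. By Lemma 5.3, we can cover $\beta^{-1}(C)\subset\mathcal B_\kappa$ by finitely many open subsets $O_i$ of sheets $\{r^i+\zeta\}$, with $\sum\operatorname{vol}O_i<\rho_0+\delta$.

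We claim that for small $\epsilon$, every $\eta$-thick point of $\Omega_{\epsilon\kappa}\cap\{a<1\}$ equals $r^i_\epsilon+\zeta$ for some $i$ and some $r^i+\zeta\in O_i$.

Otherwise take counterexamples $q_n$ with $\epsilon_n\to0$. We may assume $q_n\to b\in C$. Lemma 4.2 gives rays $\tilde r^n$, which we parametrize so that $\tilde r^n_{\epsilon_n}=q_n$. They have shape $\kappa$, and $\beta(\tilde r^n)\to b$. By properness we may assume that they converge to some $r^i+\zeta\in O_i$. Thus there are $\zeta_n\to\zeta$ and $u_n\in E$ with
$$\tilde r^n_\epsilon=r^i_\epsilon+\zeta_n+\epsilon u_n$$
as long as $\epsilon\le\epsilon_n$ and $\epsilon u_n$ is small.

Suppose $\epsilon_nu_n\not\to0$. Along a subsequence, choose $\epsilon_n'\le\epsilon_n$ so that $\epsilon_n'u_n$ tends to a small $u\ne0$. Then $\tilde r^n_{\epsilon_n'}$ converges to $b+u$. By Lemma 4.2 it also converges to $b$, which is impossible. So $\epsilon_nu_n\to0$, and $q_n$ has the required form for large $n$. This proves the claim.

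Now take $\epsilon=e^{-t}$ small. The two steps give $\operatorname{vol}A=\operatorname{vol}\phi_tA\le\rho_0+2\delta$. ∎

**Proposition 5.5.** There is a function $P$ on $\Lambda^+$, positive and polynomial in the circumferences $\ell(\gamma_i)$, such that for all Borel $A\subset\Lambda^+$ and $s>0$,
$$m\bigl(\Omega\cap\{\ell\in A,\ a<s\}\bigr)=\rho_0\,s^e\int_AP(\ell)\,d\ell.\tag{3}$$
If $\Omega$ is tied, then $m(\Omega\cap\{\operatorname{area}<1\})<\infty$. If $\Omega$ is not tied, then $\pi_*(m|_\Omega)$ is not locally finite on $\mathcal M$.

*Proof.* The shapes with given $\ell$ form the quotient of an affine space over $T$ by $\Delta$, which acts by the translations $(n_i\,\ell(\gamma_i))_i$. Let $P(\ell)$ be the volume of this quotient. Then (3) follows from (2) and $\rho\equiv\rho_0$.

By Lemma 5.2, $P$ is finite almost everywhere. So $\Delta$ has rank $\dim T$, and $P$ is given by a nonvanishing determinant whose entries are linear in the circumferences.

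If $\Omega$ is tied, the convex set $\{\ell\in\Lambda^+:\sum h_i\ell(\gamma_i)<1\}$ is bounded. Then (3) gives finiteness.

Otherwise, take a nonzero $\ell_0\ge0$ in $\Lambda$ with all circumferences zero, and a closed ball $A\subset\Lambda^+$. The function $P$ is constant in the direction $\ell_0$. So the $u_s$-invariant set
$$\Omega\cap\{\ell\in A+\mathbb R_+\ell_0,\ 1<a<2\}$$
has infinite measure. On it the area lies in a compact interval, and almost everywhere the horizontal saddle connections have lengths bounded below. By (F1), some compact subset of $\mathcal M$ has infinite mass. ∎

## 6. Dynamics in a chamber

**Proposition 6.1.** Let $\mathcal B$ be a component of $\mathcal B_\kappa$.

1. An invariant Radon measure on $\mathcal B$ carried by surfaces without horizontal saddle connections is a multiple of $\operatorname{vol}$.
2. Every leaf without horizontal saddle connections is dense.
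3. For every leaf $L$, the set $\bigcup_t g_tL$ is dense.

*Proof.* By Lemma 5.3 and (F4), we have $E=E_1\oplus\dots\oplus E_k$ according to the prime factors. Let $\mathbf a=(a_1,\dots,a_k)$ be their areas. One-parameter subgroups acting on a single factor lift to the cover $\mathcal B$. Horizontal scalings give $\mathcal B\cong\mathbb R_+^k\times\mathcal B^1$, where $\mathcal B^1=\{\mathbf a=(1,\dots,1)\}$ is connected and has finite volume. Give $\mathcal B$ the Finsler metric of (F5).

*The flow $g_t$ is mixing on $\mathcal B^1$.* Consider the foliations $x=\text{const}$ and $y=\text{const}$ of $\mathcal B^1$. The area of every connected component of the surface is constant on $\mathcal B^1$, so (F5) applies componentwise to their tangent vectors.

Let $b$ be forward recurrent, and take a path from $b$ with $x$ constant. Its length does not grow under $g_t$, so all its points return to a compact set. By (F5) and dominated convergence, its length tends to zero. Thus almost every leaf of the first foliation lies in a stable set. Symmetrically, almost every leaf of the second lies in an unstable set.

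By (F5), a weak accumulation point of $f\circ g_t$ is annihilated, as a distribution, by the vector fields tangent to either foliation, and hence by their brackets. The upper and lower unipotent flows of the $j$th factor are tangent to these foliations, and their bracket generates the geodesic flow of that factor. These $k$ directions and the two foliations span $T\mathcal B^1$. So the accumulation point is constant, which proves mixing.

*Expanding plaques equidistribute.* For $f\in C_c(\mathcal B)$, let $\bar f$ be the function obtained by averaging $f$ over the level sets of $\mathbf a$. It is continuous and $g_t$-invariant. For continuous $\psi$ with compact support in a product chart, put
$$F_t(y)=\int\psi(x,y)\,(f\circ g_t-\bar f)(x,y)\,dx.$$
By mixing, $F_t\to0$ weakly. For $t\ge0$ the functions $F_t$ are bounded and equicontinuous, because $g_t$ does not expand imaginary directions. Hence
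$$F_t\to0\quad\text{uniformly as }t\to\infty.\tag{4}$$

*Proof of (1).* Let $\nu$ be such a measure and put $\nu_t=(g_{-t})_*\nu$. Each $\nu_t$ satisfies the same hypotheses, and $\mathbf a_*\nu_t=\mathbf a_*\nu$.

Let $J\subset\mathbb R_+^k$ be compact and $\delta>0$. Apply (F1) to each component of the surface, and use properness of $\beta$. We get a compact $C\subset\mathbf a^{-1}(J)$ with
$$\nu_t(C)\ge(1-\delta)\,\nu(\mathbf a^{-1}J)\quad\text{for all }t.$$
In particular $\nu(\mathbf a^{-1}J)<\infty$, so the $\nu_t$ have locally uniformly bounded mass.

Take $J\supset\mathbf a(\operatorname{supp}f)$. A partition of unity near $C$, together with (4), gives
$$\Bigl|\int(f-\bar f)\,d\nu\Bigr|=\Bigl|\int(f\circ g_t-\bar f)\,d\nu_t\Bigr|\le o(1)+2\delta\|f\|_\infty\,\nu(\mathbf a^{-1}J).$$
So $\int f\,d\nu=\int\bar f\,d\nu$, and $\nu$ is determined by $\mathbf a_*\nu$.

Scaling the $j$th factor horizontally by $s$ preserves each leaf and multiplies the mass of sets by $s^{\dim E_j}$. Hence $\mathbf a_*\nu$ is a multiple of $\prod a_j^{\dim E_j-1}da_j$. The same holds for $\operatorname{vol}$, which proves (1).

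*Proof of (2) and (3).* Take a nonzero $f\ge0$ in $C_c(\mathcal B)$ and a level set $S$ of $\mathbf a$ on which $\bar f>0$. Every leaf meets $S$. By (4), for each compact $C\subset S$ and all sufficiently large $t$, the image under $g_t$ of any leaf meeting $C$ meets $\{f>0\}$. This proves (3).

If $L$ has no horizontal saddle connections, (F1) gives one compact $C\subset S$ that meets $g_{-t}L$ for every $t$. So $L$ meets $\{f>0\}$, which proves (2). ∎

**Proposition 6.2.** Let $\Omega$ be a chamber.

1. An invariant Radon measure on $\Omega$ carried by exact pairs is a multiple of $m$.
2. Every exact leaf of $\Omega$ is dense in $\Omega$.
3. For every leaf $L\subset\Omega$, the set $\bigcup_t\phi_tL$ is dense in $\Omega$.

*Proof.* For a ray $r$ and small $v\in E$, the correspondence $r+iv\leftrightarrow r_\epsilon+iv$ identifies a transversal in $\mathcal B_\kappa$ with a transversal in $\Omega$. Changing $\epsilon$, changing the representative of $r$, or moving $r$ along its leaf in $\mathcal B_\kappa$ only slides the second transversal along leaves of $\Omega$.

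(1) It follows that an invariant measure $dx\,d\lambda$ on $\Omega$ defines an invariant Radon measure on $\mathcal B_\kappa$ with the same transverse measures $\lambda$. By equation (1), it is carried by surfaces without horizontal saddle connections. By Proposition 6.1, $\lambda$ is a constant multiple of $dv$ near each ray. Every leaf of $\Omega$ contains a ray, so the measure is locally a constant multiple of $m$. As $\Omega$ is connected, the constant is global.

(2) Let $L$ be an exact leaf. Its closure is a union of leaves. Given $q\in\overline L$, take a ray in the leaf of $q$, lying in a component $\mathcal B$. The leaves of $\Omega$ containing rays from $\mathcal B$ form an open neighborhood $\Omega(\mathcal B)$ of $q$, which therefore contains $L$. By Proposition 6.1(2), $L$ is dense in $\Omega(\mathcal B)$. Thus $\overline L$ is open as well as closed, and equals $\Omega$.

(3) By Proposition 6.1(3), the closure of $\bigcup_t\phi_tL$ contains some $\Omega(\mathcal B)$. This open set contains an exact leaf, so (2) applies. ∎

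## 7. Proof of the Theorem

We return to $\mathcal Z$ itself. Proposition 6.2(1) and (2) hold trivially when $K=X$.

For a chamber $\Omega$, let $\Omega^\circ\subset\mathcal M$ be the image of its exact pairs. An exact pair is determined by its surface. So by Proposition 3.1, the sets $\Omega^\circ$ partition $\mathcal M$ into Borel unions of leaves.

### Construction of $\nu_q$ and proof of (a)

Let $\Xi$ be the set of all horizontal saddle connections of $q$, and let $\Xi'$ be the set of tied ones. The two pairs have the same cylinders. Adding the classes in the definition of "free" gives $w_0\in V$ that is zero on $\Xi'$ and positive on $\Xi\setminus\Xi'$.

*The pair $(q,\Xi')$ is collapsible.* If $\Xi'=\Xi$, this is Proposition 3.1 or the periodic case. Otherwise take a ray $v+\epsilon w+iy$ in the leaf of $(q,\Xi)$, with triangulation $\tau$. Fix a small $\delta>0$. For small $\epsilon$, the periods
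$$v+\delta w_0+\epsilon w+iy$$
define surfaces in the same leaf. As $\epsilon\to0$, the lengths of $\Xi'$ tend to zero, while the triangles with a free side have nondegenerate limits. So $\tau$ is uniformly good relative to $\Xi'$. Lemma 4.1(1) and (2) give thickness.

Let $\Omega_q$ be the chamber of $(q,\Xi')$.

*The chamber $\Omega_q$ is tied.* Suppose $w\in V$ is nonnegative on $\Xi'$ and zero on all core curves. For large $R$, the class $w+Rw_0$ is nonnegative on $\Xi$. By the definition of $\Xi'$, it vanishes on $\Xi'$. Hence so does $w$.

By Proposition 5.5, or by §3 in the periodic case, the invariant measure $\pi_*(m|_{\Omega_q})$ corresponds to a finite horospherical measure. Let $\nu_q$ be its normalization. It is ergodic, by Proposition 6.2(1) applied to restrictions of $m$ to Borel unions of leaves. This proves (a).

### Proof of (b) and (d)

Let $\nu$ be an invariant Radon measure on $\mathcal M$. Its restriction to $\Omega^\circ$ lifts to an invariant Radon measure on $\Omega$ carried by exact pairs. By Proposition 6.2,
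$$\nu|_{\Omega^\circ}=c_\Omega\,\pi_*(m|_\Omega).$$
By Proposition 5.5, $c_\Omega=0$ unless $\Omega$ is tied.

Suppose $\nu$ is ergodic. The list of heights of horizontal cylinders is constant on leaves, so it is almost everywhere constant. Only countably many chambers have that list. So $\nu$ is carried by a single $\Omega^\circ$, and $\Omega$ is tied. For $q\in\Omega^\circ$, every horizontal saddle connection is then tied, so $\Omega=\Omega_q$. This proves (b).

In (d), $\nu$ is carried by the countably many sets $\Omega^\circ$ without cylinders. Such a chamber is tied only if $\Xi=\emptyset$, since otherwise its own length vector violates the definition. So $\nu$ is a multiple of the flat measure.

### Proof of (c)

Let $L\subset\mathcal M$ be the leaf of $q$. We show that $\overline L=\overline{\pi(\Omega_q)}$; restricting to area one then gives $\overline{W(q)}=\operatorname{supp}\nu_q$. This is clear for horizontally periodic $q$, so suppose $q$ is not horizontally periodic. Certainly $L\subset\pi(\Omega_q)$.

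Let $\Omega$ be the chamber of the exact pair $(q,\Xi)$. By Proposition 6.2(2), $\overline L\supset\pi(\Omega)$. In particular $\overline L\supset\phi_tL$ for every $t$. The pairs $(q,\Xi)$ and $(q,\Xi')$ have the same cylinders, so their flows $\phi_t$ agree on underlying surfaces. Proposition 6.2(3), applied in $\Omega_q$, now gives $\overline L\supset\pi(\Omega_q)$.

Finally, let $\Omega_1$ and $\Omega_2$ be tied chambers whose images have the same closure. Assume $\dim\Omega_1\le\dim\Omega_2$. Choose $q\in\Omega_2^\circ$ and $q_n\in\Omega_1^\circ$ with $q_n\to q$. Let $K,E$ and $K_n,E_n$ be the associated data.

Because $\Omega_1$ is tied, the horizontal saddle connections of $q_n$ have bounded length. Together with one crossing saddle connection of bounded length in each cylinder, they generate $H_1(K_n,\Sigma)$. Pass to a subsequence on which the homology classes of these generators are constant in a chart about $q$, and on which their imaginary periods, each equal to zero or a height, are constant. Then $E_n$ is constant and $y_n-y\in E_n$.

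In the limit these classes are represented by paths in $K$. Indeed, horizontal saddle connections converge to chains of horizontal saddle connections, and horizontal cylinders of fixed height converge to horizontal cylinders. Hence $E\subset E_n$, and the dimension inequality gives $E=E_n$.

So the images of $\Omega_1$ and $\Omega_2$ share an open piece of the affine space $q+V+iE$. Almost every point of this piece is exact in both chambers. Therefore $\Omega_1=\Omega_2$. ∎

## 8. Examples

**Strata.** Let $\mathcal M$ be a component of a stratum. Form a directed graph with one vertex for each horizontal cylinder or minimal component of $q$. For each horizontal saddle connection, draw an edge from the piece below it to the piece above it.

By the cohomology sequence of the triple $(X,\Sigma\cup\Xi,\Sigma)$, the space $\Lambda$ is the space of circulations on this graph. Nonnegative circulations are nonnegative combinations of directed cycles. Hence *a saddle connection is free exactly when it lies on a directed cycle that avoids all cylinder vertices*.

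For example, glue a cylinder and two horizontally minimal slit tori cyclically, to obtain a surface in $\mathcal H(4)$. The saddle connection between the two tori is tied, although it borders no cylinder.

**Corollary.** The ergodic horospherical probability measures on $\mathcal H(2)$ are exactly:

1. the Masur–Veech measure;
2. the volumes on closed horospheres of horizontally periodic surfaces;
3. for each $h>0$, one measure carried by tori with a horizontal slit into which a cylinder of height $h$ is glued.

*Proof.* By the Theorem, it remains to consider a surface that has a horizontal cylinder but is not horizontally periodic. One of its three outgoing horizontal separatrices is infinite, so it has at most two horizontal saddle connections.

The top and bottom of the cylinder have equal length. They are different sets of saddle connections, since the cylinder is not the whole surface. So each is a single saddle connection, and the complement is a slit torus.

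For fixed $h$, the space of such pairs is connected, and each is collapsible by shrinking the slit. So it is a single tied chamber. ∎

The surfaces in (3) are those considered in [SSWY, §5.2]. Here $e=2$. By the volume formula of §5, the circumference $\ell$ and twist $\theta$ have density proportional to $(1-h\ell)\,d\ell\,d\theta$ on $0\le\theta<\ell<1/h$.
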